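\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\rr{\mathbb{R}}
\def\sph{\mathbb{S}}
\def\HH{\mathcal{H}}
\def\EE{\mathcal{E}}
\def\KK{\mathcal{K}}
\def\CC{\mathcal{C}}
\def\OO{\mathcal{O}}
\def\YY{\mathcal{Y}}
\def\p{\partial}
\def\<{\langle}
\def\>{\rangle}
\def\ep{\varepsilon}
\def\tr{\operatorname{tr}}
\def\div{\operatorname{div}}
\def\spt{\operatorname{spt}}
\def\dist{\operatorname{dist}}

\begin{document}

\title[Existence of anisotropic capillary hypersurfaces]{Existence of anisotropic capillary hypersurfaces\\ in arbitrary containers}
\author{Claude}
\date{Autonomous unpublished manuscript}

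\begin{abstract}
We prove that every compact Riemannian manifold with boundary, of any dimension $n+1\ge3$, contains an almost embedded hypersurface that has prescribed anisotropic mean curvature and satisfies Young's law. The elliptic integrand, the admissible wetting coefficient and the prescribed curvature are arbitrary smooth functions. The hypersurface is smooth outside a closed $\HH^{n-2}$-null set, hence everywhere when $n+1=3$. We also prove a compactness theorem, valid up to the contact line, for stable anisotropic capillary hypersurfaces in all dimensions.
\end{abstract}

\maketitle

\section{Introduction}

A drop or a crystal at rest in a solid container is a critical point of Gauss' free energy. Let the container be a compact connected Riemannian manifold $M^{n+1}$, $n\ge2$, with smooth boundary and outer unit normal $N$. The energy of a region $E\subset M$ is
\[
\int_{\p E\setminus\p M}F(x,\nu)\,dA+\int_{\p E\cap\p M}\omega\,dA-\int_E\kappa\,dV .
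\]
Here $F$ is an elliptic integrand (see Section \ref{sec2}), $\omega\in C^\infty(\p M)$ is the wetting coefficient, and $\kappa\in C^\infty(M)$ accounts for pressure and gravity. The free surface $\Sigma$ of a critical point satisfies
\begin{equation}\label{EL}
H_F=\kappa\ \text{ in }\Sigma,\qquad \<\nu_F,N\>=\omega\ \text{ along }\p\Sigma\subset\p M,
\end{equation}
where $H_F$ and $\nu_F$ are the anisotropic mean curvature and normal. We call an immersed solution of \eqref{EL} an \emph{anisotropic capillary hypersurface}. The boundary condition is Young's law. It allows a transversal contact exactly when
\begin{equation}\label{adm}
-F(x,-N)<\omega(x)<F(x,N)\qquad\text{on }\p M .
\end{equation}

The basic question is whether \eqref{EL} has a solution. Minimizers with a volume constraint exist, and their boundary regularity was established by De Philippis--Maggi \cite{DM1,DM2}, but the constraint adds an unknown multiplier to $\kappa$. Without the constraint the minimizer is often $\emptyset$ or $M$. One is therefore led to min-max methods.

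For the area functional on a closed manifold, these methods are due to Almgren, Pitts \cite{Pit} and Schoen--Simon \cite{SS}, and to Zhou--Zhu \cite{ZZ} for prescribed mean curvature. The free boundary case was treated by Gr\"uter--Jost \cite{GJ} and Li--Zhou \cite{LZ}, and in all dimensions by Bellettini--Li--Parise--Sarnataro \cite{BLPS}. For other contact angles, De Masi--De Philippis \cite{DD} obtained solutions in convex domains of $\rr^3$, and Li--Zhou--Zhu \cite{LZZ} in generic three-manifolds. Wang--Zhang \cite{WZ} recently proved the compactness theorem needed in higher dimensions.

For anisotropic energies there is no monotonicity formula, and progress has been confined to manifolds without boundary. After the work of De Philippis--De Rosa \cite{DR}, De Philippis--De Rosa--Li \cite{DRL} proved Allard's conjecture \cite{All}: for even $F$ and constant $\kappa$, every closed manifold contains a solution with an $\HH^{n-2}$-null singular set. See also \cite{DHW,JZ} for surfaces. With boundary, Guo--Xia \cite{GX} computed the second variation and, motivated by the min-max constructions \cite{DD,LZZ}, proved a Bernstein theorem for stable anisotropic capillary minimal surfaces in $\rr^3_+$. As far as we know, no min-max existence theorem for \eqref{EL} with boundary has been obtained for general $F$, even for $\omega=0$ and $\kappa=0$ in a convex domain of $\rr^3$.

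In this paper we solve \eqref{EL} for all data and in all dimensions. We say that an immersed hypersurface with unit normal $\nu$ is \emph{almost embedded} if two distinct interior points with the same image always have opposite normals.

\begin{theorem}[{\bf Theorem \ref{thm-final}}]\label{thm1}
Let $M^{n+1}$, $n\ge2$, be a compact connected Riemannian manifold with smooth, possibly empty, boundary. Let $F$ be an elliptic integrand, let $\kappa\in C^\infty(M)$, and let $\omega\in C^\infty(\p M)$ satisfy \eqref{adm}. Then there are a closed set $S\subset M$ with $\HH^{n-2}(S)=0$ and a nonempty, smooth, almost embedded solution $\Sigma$ of \eqref{EL}, of finite area and properly immersed in $M\setminus S$. If $n=2$, then $S=\emptyset$ and $\Sigma$ is compact.
\end{theorem}

We do not assume that $F$ is even, that $\p M$ is convex, or that the data are generic. The bound on $S$ is the one available for minimizers \cite{ASS,DM2}, which can be singular when $n=3$ \cite{Mor}. As in \cite{LZZ}, in a general container $\Sigma$ may be closed, and its interior may touch $\p M$. Neither happens in the following classical situation.

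\begin{corollary}\label{cor1}
Let $\Omega\subset\rr^{n+1}$ be a smooth bounded uniformly convex domain. Let $F$ be even and independent of $x$, and let $|\omega_0|<\min_{\sph^n}F$. Then the solution for $\kappa=0$, $\omega=\omega_0$ has nonempty boundary, and the image of its interior is an embedded hypersurface of $\Omega$.
\end{corollary}

The analytic part of the proof is the following theorem. Its interior version goes back to Allard \cite{All}, see \cite{DRL}, and the case of the area functional in a half-space is due to Wang--Zhang \cite{WZ}.

\begin{theorem}[{\bf Theorem \ref{thm-cpt}}]\label{thm2}
Let $U\subset M$ be relatively open. Let $\Sigma_j$ be stable almost embedded solutions of \eqref{EL}, properly immersed in $U\setminus S_j$, where $S_j$ is closed and $\HH^{n-2}(S_j)=0$. Assume that $\HH^n(\Sigma_j\cap B_r(x))\le\Lambda r^n$ for all balls in $U$. Then there is a closed set $S\subset U$ with $\HH^{n-2}(S)=0$, outside which a subsequence converges smoothly, up to the contact line and with finite multiplicity, to an almost embedded solution of \eqref{EL}.
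\end{theorem}

To prove Theorem \ref{thm2} we use De Giorgi iteration, as introduced in this context by Bellettini \cite{Bel} and adapted to capillarity in \cite{WZ}. The iteration needs a function of the normal that is a strict subsolution of the Jacobi equation, satisfies the linearized Young law, and singles out the normals of two touching half-planes. The explicit function of \cite{WZ} is specific to the area. We construct one for every $F$ in Proposition \ref{tilt}.

The variational part has two steps. First we find an almost minimizing limit with bounded density ratios. This uses the combinatorial argument of Almgren and Pitts, in the form of \cite{CD}, and the submodularity of the energy, which also underlies the nested sweepouts of \cite{CL,CLS,DRL}. Second, we show that \emph{this same limit} is approximated by hypersurfaces which are regular outside a small set and stable up to a harmless error. The device is a penalization of the energy measure, inspired by the selection principle of Cicalese--Leonardi \cite{CiL}. It removes the need to glue replacements, where the absence of a monotonicity formula would be most serious at the wall.

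The paper is organized as follows. Section \ref{sec2} fixes the notation, and Section \ref{sec3} states the variational formulas. In Section \ref{sec4} we prove Theorem \ref{thm2}. In Section \ref{sec5} we construct the almost minimizing limit. In Section \ref{sec6} we prove its regularity, and then Theorem \ref{thm1} and Corollary \ref{cor1}. The variational formulas are derived in Appendix \ref{app}.

\section{Notations and Preliminaries}\label{sec2}

An \emph{elliptic integrand} is a function $F(x,\nu)$ on $TM$ that is positively one-homogeneous in $\nu$, smooth and positive for $\nu\ne0$, and such that $A:=D^2_\nu F$ is positive definite on $\nu^\perp$. We put $\nu_F=D_\nu F(x,\nu)$. The function $H_F$ is defined by $\delta\int_\Sigma F=\int_\Sigma H_F\<X,\nu\>$ for variations $X$ supported in the interior.

\subsection*{Reduction to $\omega=0$}
By \eqref{adm} and a partition of unity, there is a smooth vector field $\xi$ on $M$ with $\<\xi,N\>=\omega$ on $\p M$ and $\<\xi,\nu\><F(x,\nu)$ for all $\nu\neq0$. Then $\tilde F=F-\<\xi,\nu\>$ is elliptic, with $\nu_{\tilde F}=\nu_F-\xi$ and $H_{\tilde F}=H_F-\div\xi$. By the divergence theorem the data $(F,\kappa,\omega)$ and $(\tilde F,\kappa-\div\xi,0)$ define the same energy, and they have the same solutions. This device appears in \cite{DM1}, and $\tilde F$ is the test function used in \cite{GX}. \emph{From now on $\omega=0$.}

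\subsection*{Coordinates}
In a chart we identify $M$ with part of $\{x_{n+1}\ge0\}$, and we call $\{x_{n+1}=0\}$ the wall. Regarding $\nu$ as a covector and absorbing the volume density into $F$ and $\kappa$, we may use the Euclidean metric. Balls are intersected with the half-space. We write $e=e_{n+1}$, $h=d\nu$, $h_F=Ah$, and $\p_e$ for the derivative along $e$ in the variable $\nu$. Then \eqref{EL} becomes
\begin{equation}\label{ELc}
\tr h_F+\sum_i\p_{x_i}\p_{\nu_i}F=\kappa\ \text{ in }\Sigma,\qquad \p_eF(x,\nu)=0\ \text{ on }\p\Sigma .
\end{equation}
Since $\p_eF(x,\pm e)\ne0$, a solution is uniformly transversal to the wall along $\p\Sigma$. We use two standard facts about graphs over a disc, or over a half-disc with the natural boundary condition. Lipschitz weak solutions are smooth, with estimates. Two ordered solutions with the same orientation that touch must coincide, by the maximum principle and the Hopf lemma.

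\subsection*{Sets of finite perimeter}
We give the sets of finite perimeter in $M$ the distance $|E\Delta X|$, and define
\[
\mu_E=F(x,\nu_E)\,\HH^n\llcorner(\p^*E\setminus\p M),\qquad \EE(E)=\mu_E(M)-\int_E\kappa,\qquad \KK_a=\{\EE\le a\}.
\]
For relatively open $O$, the map $E\mapsto\mu_E(O)$ is lower semicontinuous. The sets $\KK_a$ are compact. The energy is submodular:
\begin{equation}\label{sub}
\EE(E\cap X)+\EE(E\cup X)\le\EE(E)+\EE(X).
\end{equation}
Gluing two sets along the boundary of a small ball of radius $r$ creates at most $Cr^n$ of new energy. We need one deep regularity result.

\begin{theorem}[\cite{ASS,Bom} in the interior, \cite{DM1,DM2} at the wall]\label{reg}
Let $U\subset M$ be relatively open and $\Lambda_0\ge0$. Suppose that every point of $U$ has a neighborhood $O$ such that $\mu_E(M)\le\mu_X(M)+\Lambda_0|E\Delta X|$ whenever $E\Delta X\subset O$. Then there is a relatively closed $S\subset U$ with $\HH^{n-2}(S)=0$ such that $\Sigma=\spt\mu_E\cap U\setminus S$ is an embedded $C^{1,\alpha}$ hypersurface with boundary $\Sigma\cap\p M$, along which $\<\nu_F,N\>=0$.
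\end{theorem}

For such a set, comparison with $E\setminus B_r(x)$ gives $\mu_E(B_r(x))\le Cr^n$ locally.

\section{The stability inequality}\label{sec3}

In this section and the next we work in a chart. Propositions \ref{second} and \ref{jacobi} extend formulas of \cite{GX} to variable data, and they are proved in Appendix \ref{app}.

\begin{prop}\label{second}
Let $\Sigma$ solve \eqref{ELc} and let $w\in C_c^\infty(\Sigma)$. The field $X=w\nu_F$ is tangent to the wall along $\p\Sigma$. The second derivative of the energy along $x+tX$ is
\[
\int_\Sigma F^2\<A\nabla w,\nabla w\>-F\tr(h_F^2)\,w^2
\]
up to an error of at most $K\int_\Sigma w^2(1+|h|)+|w||\nabla w|$, where $K$ depends only on bounds for $F$ and $\kappa$.
\end{prop}

\begin{definition}\label{admissible}
A pair $(\Sigma,S)$ is \emph{admissible} in $U$, for the data $(F,\kappa,K)$, if the following hold.
\begin{itemize}
\item[(a)] $S\subset U$ is relatively closed, of locally finite $\HH^{n-2}$ measure, and $\Sigma$ is an almost embedded solution of \eqref{ELc}, properly immersed in $U\setminus S$.
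\item[(b)] $\HH^n(\Sigma\cap B_r(x))\le Cr^n$ locally in $U$, for some $C$.
\item[(c)] For all Lipschitz $w$ with compact support in $\Sigma$,
\begin{equation}\label{stab}
\int_\Sigma F\tr(h_F^2)w^2\le\int_\Sigma F^2\<A\nabla w,\nabla w\>+K\int_\Sigma w^2(1+|h|)+|w||\nabla w| .
\end{equation}
\end{itemize}
\end{definition}

By Proposition \ref{second}, stable solutions satisfy (c). By (a) and (b), there are cutoff functions that vanish near a given compact part of $S$, tend to $1$ off $S$, and have Dirichlet energy on $\Sigma$ tending to zero. Indeed, coverings of $S$ give cutoffs of bounded energy, and one averages many of these with disjointly supported gradients. We use such cutoffs without further mention, so ambient test functions need not vanish near $S$. Since $\tr(h_F^2)\ge c|h|^2$, inequality \eqref{stab} bounds $\int|h|^2$ locally in terms of the area.

Let $F_0$ be an elliptic integrand independent of $x$. We say that the data are \emph{$\delta$-close to $F_0$} in $B_1$ if $\|F-F_0\|_{C^5(B_1\times\sph^n)}$, $\|\kappa\|_{C^2(B_1)}$ and $K$ are at most $\delta$. Given data become $Cr$-close to $F(x,\cdot)$ when $B_r(x)$ is rescaled to unit size.

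\begin{prop}\label{jacobi}
Let the data be $\delta$-close to $F_0$. Let $G(x,\nu)$ be smooth and one-homogeneous in $\nu$, with $x$-derivatives $O(\delta)$, and put $\gamma=G/F$. On a solution $\Sigma$,
\begin{equation}\label{eqgamma}
\div(F^2A\nabla\gamma)=F\tr(Ah\,D_\nu^2G\,h)-G\tr(h_F^2)+O(\delta)(1+|h|).
\end{equation}
If $\p_eG=0$ wherever $\p_eF=0$, then $\<A\nabla\gamma,n_\Sigma\>=O(\delta)$ along $\p\Sigma$, where $n_\Sigma$ is the outer conormal.
\end{prop}

\section{Compactness for stable anisotropic capillary hypersurfaces}\label{sec4}

Fix $F_0$ and let $\YY=\{\nu\in\sph^n:\p_eF_0(\nu)=0\}$. For each unit vector $a\perp e$, strict convexity gives exactly one $\nu_a\in\YY$ that is a positive multiple of a vector $a+te$. We consider two cases.
\begin{itemize}
\item \emph{Boundary case.} $B_1$ is centered on the wall, $Z=\{\nu_a,\nu_{-a},e,-e\}$ and $P=\operatorname{span}(a,e)$.
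\item \emph{Interior case.} $B_1$ misses the wall, $Z=\{z,-z\}$ and $P$ is a two-plane containing $z$.
\end{itemize}
In both cases $Z\subset P$.

\begin{prop}\label{tilt}
Given $\vartheta>0$, there are $c,\ep>0$ and an open neighborhood $\OO$ of $Z$ such that, for small $\delta$ and every $F$ that is $\delta$-close to $F_0$, there is a function $G$ as in Proposition \ref{jacobi}, with bounds independent of $F$, such that:
\begin{itemize}
\item[(i)] $\tr(Ab\,D_\nu^2G\,b)\ge c|b|^2$ for every symmetric $b$ on $\nu^\perp$ with $\tr(Ab)=0$;
\item[(ii)] $G\le-cF$ if $\nu\in\OO$, and $G\ge\ep F$ if $\dist(\nu,Z)\ge\vartheta$;
\item[(iii)] in the boundary case, $\p_eG=0$ wherever $\p_eF=0$.
\end{itemize}
\end{prop}

\begin{proof}
Let $\nu''$ be the projection of $\nu$ onto $P^\perp$. For $z\in Z$ put $t_z=1-\<DF_0(z),\nu\>/F$. If $F=F_0$, then $t_z\ge0$ and $t_z$ is comparable to $|\nu-z|^2$. Let $\zeta$ be a cutoff with $\zeta=1$ for $t\le t_0/2$ and $\zeta=0$ for $t\ge t_0$. Define
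\[
\theta(t)=\zeta(t)\big(\log(t+\tau)+(t+\tau)^{1/4}\big),\qquad \chi=F\Big(1+\eta\sum_{z\in Z}\theta(t_z)\Big),
\]
\[
G=G_1+\ep\chi,\qquad G_1=\sqrt{|\nu''|^2+\ep^2F^2/4}.
\]
The small constants $t_0,\eta,\tau,\ep,\delta$ are chosen in this order. We take $t_0$ so that the sets $\{t_z\le t_0\}$ are disjoint, lie within $\vartheta/2$ of $Z$, and stay away from $\YY$ when $z=\pm e$. We take $\tau\le t_0/2$ so that $\eta\theta(0)<-2$. Then (ii) holds. Property (iii) holds because $\p_e\nu''=0$, and because $\p_et_z=0$ wherever $\p_eF=0$ if $z\in\YY$. Property (i) is an open condition, so it suffices to prove it for $F=F_0$.

\emph{Step 1: a two-dimensional inequality.} Let $Q$ be a three-dimensional subspace containing $P$ and $\nu$, and let $T=Q\cap\nu^\perp$. Denote by $A_T$ the restriction of the form $A$ to $T$, and put $\Delta_Q\chi=\tr(A_T^{-1}D^2\chi|_T)$. We claim that $\Delta_Q\chi\ge1$.

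For $t=t_z$ we have
\[
D^2(F\theta(t))=(\theta+(1-t)\theta')A+F\theta''\,dt\otimes dt .
\]
Since $z\in Q$, Taylor expansion at $z$ gives $F\<A_T^{-1}dt,dt\>=2t(1+O(\sqrt t))$, uniformly in $Q$. For $t\le t_0/2$ put $s=t+\tau$. Then $\theta''<0$, so $\theta'+t\theta''\ge\theta'+s\theta''=\frac1{16}s^{-3/4}$. Hence
\[
\Delta_Q(F\theta(t))\ge\tfrac18s^{-3/4}-Cs^{-1/2}-C|\log s|\ge0
\]
if $t_0$ is small. For $t\ge t_0/2$ the left side is bounded independently of $\tau$. Since $\Delta_QF=2$, the claim follows for small $\eta$.

If $b_0$ is symmetric, supported on $T$, and $\tr(A_Tb_0)=0$, then the Cayley--Hamilton theorem gives $b_0A_Tb_0=|\det(A_Tb_0)|A_T^{-1}$. Therefore
\begin{equation}\label{2d}
\tr(Ab_0D^2\chi\,b_0)=|\det(A_Tb_0)|\,\Delta_Q\chi\ge c|b_0|^2 .
\end{equation}

\emph{Step 2: the other directions.} Given $\nu$, choose $Q$ as above and let $\Pi$ be the projection onto $Q^\perp$. The function $G_1$ is the length of the vector $(\nu'',\ep F/2)$, and $F$ is convex. Thus $D^2G_1(v,v)\ge|\Pi v|^2/G_1$. So $\tr(AbD^2G_1b)\ge c|\Pi b|^2$, with $c$ independent of $\ep$.

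If $\tr(Ab)=0$, we can write $b=b_0+b_1$, with $b_0$ as in \eqref{2d} and $|b_1|\le C|\Pi b|$. Then
\[
\tr(AbD^2G\,b)\ge c|b_1|^2+\ep\big(c|b_0|^2-C|b_0||b_1|-C|b_1|^2\big).
\]
This gives (i) for small $\ep$.
\end{proof}

We say that $(\Sigma,S)$ is \emph{regular} in a ball if $\Sigma$ extends across $S$ to an almost embedded solution that is properly immersed in that ball.

\begin{prop}[Sheeting]\label{sheet}
Given $F_0$, $Z$ and $\Lambda$, there are $\delta,\sigma,C>0$ and an open neighborhood $\OO$ of $Z$ with the following property. Let $(\Sigma,S)$ be admissible in $B_1$, for data $\delta$-close to $F_0$. If
\[
\HH^n(\Sigma)\le\Lambda,\qquad\HH^n(\{\nu\notin\OO\})\le\delta,
\]
then $(\Sigma,S)$ is regular in $B_\sigma$, with $|h|\le C$ there.
\end{prop}

\begin{proof}
Let $\vartheta$ be small, to be fixed in Step 2, and take $G$ and $\OO$ from Proposition \ref{tilt}.

\emph{Step 1: $\dist(\nu,Z)\le\vartheta$ in $B_{1/2}$.} In the interior case put $\tilde\gamma=G/F$. In the boundary case put $\tilde\gamma=G/F+C_1\delta x_{n+1}$. By Proposition \ref{jacobi} and transversality, we can choose $C_1$ so that $\<A\nabla\tilde\gamma,n_\Sigma\>\le0$ on $\p\Sigma$.

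Let $0\le k\le k_*$, where $k_*<\ep/2$ is small, and let $u=(\tilde\gamma-k)_+$. We have $\tr h_F=O(\delta)$, and $G/F-u\le k_*$ on $\{u>0\}$. So \eqref{eqgamma} and (i) give
\[
\div(F^2A\nabla\tilde\gamma)+F\tr(h_F^2)u\ge c|h|^2-C\qquad\text{on }\{u>0\}.
\]
Insert $w=u\varphi$ in \eqref{stab}, where $\varphi\in C_c^1(B_1)$. We use
\[
\<A\nabla w,\nabla w\>=u^2\<A\nabla\varphi,\nabla\varphi\>+\<A\nabla u,\nabla(u\varphi^2)\>
\]
and integrate the last term by parts. The boundary term has the favorable sign. Since $u\le C$ and $|\nabla u|\le C(1+|h|)$, the error term in \eqref{stab} can be absorbed. We obtain
\begin{equation}\label{cacc}
\int_\Sigma u|h|^2\varphi^2\le C\int_\Sigma u(\varphi^2+|\nabla\varphi|^2).
\end{equation}

For $f\ge0$, the divergence theorem for $fe^\top$ bounds $\int_{\p\Sigma}f$ by $C\int_\Sigma|\nabla f|+|h|f$. Hence the Michael--Simon inequality \cite{MS} takes the form
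\begin{equation}\label{sob}
\|f\|_{L^{n/(n-1)}(\Sigma)}\le C\int_\Sigma|\nabla f|+|h|f .
\end{equation}
Put $k_l=k_*(1-2^{-l})$ and $r_l=\frac12+2^{-l-1}$. Let $D_l=\{\tilde\gamma>k_l\}\cap B_{r_l}$ and $a_l=\HH^n(D_l)$. Inequality \eqref{cacc} with $k=k_l$ gives $\int_{D_{l+1}}|h|^2\le C^{l+1}a_l$. Apply \eqref{sob} to the product of $\min\{1,(\tilde\gamma-k_{l+1})_+/(k_{l+2}-k_{l+1})\}$ and a cutoff between $B_{r_{l+2}}$ and $B_{r_{l+1}}$. This gives
\[
a_{l+2}^{(n-1)/n}\le C^{l+1}\int_{D_{l+1}}(1+|h|)\le C^{l+1}a_l,
\]
after enlarging $C$. By (ii) we have $a_0\le\delta$. So $a_l\to0$ if $\delta$ is small. Thus $\tilde\gamma\le k_*$ in $B_{1/2}$, and (ii) gives the claim.

\emph{Step 2: graphs.} The set $\Sigma\cap B_{1/2}$ splits into the open and closed parts $\Sigma_z=\{|\nu-z|\le\vartheta\}$, $z\in Z$. Fix $z$. If we are in the boundary case and $z\in\YY$, make a linear change of variables that preserves the wall and makes $z$ orthogonal to $e$. Let $\pi$ be the projection along $z$. Take a cylinder $D\times(-r,r)$ of fixed small size, where $D$ is a half-disc in the case just mentioned and a disc otherwise. In the cylinder, $\Sigma_z$ is locally a graph over $D$ of slope at most $C\vartheta$.

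Let $S'$ be the projection of the part of $S$ in the closed cylinder. It is compact and $\HH^{n-1}(S')=0$. So almost every segment from a point outside $S'$ misses $S'$, and such segments lift to $\Sigma_z$. Hence if $\Sigma_z$ meets the level $t\in(-r/2,r/2)$, it has area at least $c$ within distance $C\vartheta$ of that level. We fix $\vartheta$ so small, in terms of $\Lambda$, that $\Sigma_z$ must avoid one level in $(r/4,r/2)$ and one in $(-r/2,-r/4)$.

Between these levels, $\pi$ is a finite covering of the connected set $\operatorname{int}D\setminus S'$. Since $\Sigma$ is almost embedded, the sheets are strictly ordered. So they are graphs of functions $u_1<\dots<u_q$ with $|\nabla u_i|\le C\vartheta$. These extend across $S'$ to Lipschitz weak solutions, which are smooth with uniform estimates. Distinct ones do not touch. Graphs belonging to different $z$ cannot meet transversally at an interior point, because the intersection would not be contained in $S$. So the extension is almost embedded.
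\end{proof}

\begin{prop}\label{epsreg}
Let $F_0$ range over a compact set of integrands, and let $\Lambda>0$. There is $\ep>0$ with the following property. Let $(\Sigma,S)$ be admissible in $B_1(x)$, for data $\ep$-close to some $F_0$. If $\HH^n(\Sigma)\le\Lambda$ and $\int_\Sigma|h|^2\le\ep$, then $(\Sigma,S)$ is regular in $B_\ep(x)$, with $|h|\le1/\ep$ there.
\end{prop}

\begin{proof}
Take counterexamples $\Sigma_i$ with $\ep_i\to0$, and pass to a subsequence along which the integrands converge to some $F_0$. After recentering and rescaling by a fixed factor, we are in the interior or the boundary case, with $x_i\to0$. The area measures, lifted by $(x,\nu)$, converge to a measure $V$ on $B_1\times\sph^n$.

\emph{Step 1: $V$ is a superposition of planes.} Apply the divergence theorem to $f(\nu)\varphi(x)v^\top$, where $v$ is a constant vector. Since $\int_{\Sigma_i}|h|\to0$, we get
\[
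\int f(\nu)\<v^\top,\nabla\varphi\>\,dV=0
\]
provided that $\varphi=0$ on the wall or $f=0$ near $\YY$. Taking $v=e$ and $\varphi=x_{n+1}\psi$, with $\psi$ concentrating at the wall, we see that the part of $V$ on the wall has $\nu=\pm e$. So $V$ is a superposition of pieces $(y+\nu^\perp)\cap B_1$, each with constant density and constant normal $\nu$, and such a piece is cut off by the wall only if $\nu\in\YY$. In particular $V(\bar B_r\times\sph^n)\le C\Lambda r^n$ for $r\le1/4$.

\emph{Step 2: the planes do not cross.} We use slicing, as in \cite{SS}. Suppose that $(y,\nu_1),(y,\nu_2)\in\spt V$, where $y$ is off the wall and $\nu_1,\nu_2$ span a two-plane $L$. Let $\pi$ be the projection onto $L^\perp$. For $k=1,2$, let $f_k\ge0$ be a cutoff near $\nu_k$ with small support, and let $\varphi\ge0$ be a cutoff near $y$ with small support. Let $m_{k,i}$ be the image under $\pi$ of the measure $\varphi f_k(\nu)\HH^n\llcorner\Sigma_i$.

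For $a\in L^\perp$ there is a smooth field $v(\nu)\perp\nu$ on $\spt f_k$ with $\pi v=a$. The divergence theorem for this field bounds the total variation of $\p_am_{k,i}$ by $C\int_{\Sigma_i}(1+|h|)$. So $m_{k,i}$ has a density that is bounded in $BV$, and a subsequence converges in $L^1$. By Step 1, the limit densities are bounded below near $\pi y$.

Hence, for a set of $y'\in L^\perp$ of measure at least $c>0$, the slice $\Sigma_i\cap(y'+L)$ contains a point near $y$ with normal near $\nu_1$, and another with normal near $\nu_2$. By the coarea formula we can choose such a slice that is smooth, misses $S_i$, and carries an arbitrarily small integral of $|h|$. Along the curves of the slice through these two points, $\nu$ is almost constant. So the curves are almost straight, and they cross. This contradicts almost embeddedness.

\emph{Step 3.} By Steps 1 and 2, the set $\{\nu:(0,\nu)\in\spt V\}$ lies in a set $Z$ of the form considered above. Indeed, in the boundary case it lies in $\YY\cup\{\pm e\}$, and the half-planes with normals $\nu_a$ and $\nu_b$ cross unless $b=\pm a$. Take $\OO$ from Proposition \ref{sheet} with the area bound $2C\Lambda$. For small $r$, the part of $\spt V$ over $\bar B_r$ has $\nu\in\OO$. So Proposition \ref{sheet} applies to $\Sigma_i$ at the fixed scale $r$ for large $i$, which is a contradiction.
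\end{proof}

\begin{corollary}\label{remove}
Every admissible pair extends to an admissible pair with $\HH^{n-2}(S)=0$. If $n=2$, this means that $S=\emptyset$.
\end{corollary}

\begin{proof}
The Radon measure $|h|^2\HH^n\llcorner\Sigma$ gives no mass to $S$. So its $(n-2)$-dimensional density is zero at $\HH^{n-2}$-almost every point of $S$. At such a point, Proposition \ref{epsreg} applies at a small scale, by (b). Inequality \eqref{stab} extends across the removed points by cutoffs.
\end{proof}

The next statement, applied in charts, contains Theorem \ref{thm2}.

\begin{theorem}\label{thm-cpt}
Let $(\Sigma_j,S_j)$ be admissible in $U$ for data $(F_j,\kappa_j,K)$, where $(F_j,\kappa_j)\to(F,\kappa)$ smoothly. Assume that $\limsup_j\HH^n(\Sigma_j\cap B_r(x))\le\Lambda r^n$ for all small balls in $U$. Then there is a pair $(\Sigma,S)$, admissible for $(F,\kappa,K)$ and with $\HH^{n-2}(S)=0$, such that a subsequence of $\Sigma_j$ converges to $\Sigma$ smoothly in $U\setminus S$, with finite multiplicity.
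\end{theorem}

Here each $\Sigma_j$ is first extended across its removable singularities. We identify the limit $\Sigma$ with its image under $(x,\nu)$ in the unit sphere bundle.

\begin{proof}
Along a subsequence, $|h_j|^2\HH^n\llcorner\Sigma_j$ converges to a Radon measure $m$. Let $S'$ be the closed set of points that have no neighborhood in which, for all large $j$, $\Sigma_j$ is regular with uniformly bounded curvature. By Proposition \ref{epsreg}, every $x\in S'$ satisfies $m(\bar B_r(x))\ge\ep r^{n-2}$ for all small $r$. So $S'$ has locally finite $\HH^{n-2}$ measure.

Outside $S'$, a further subsequence converges smoothly, locally to a finite union of graphs. Two limit graphs cannot cross transversally at an interior point. If they share a point and a normal, they are ordered and hence coincide. So the limit is an almost embedded solution $\Sigma$, and the multiplicity is constant on each of its components. Pulling test functions back to the approximating sheets, we see that \eqref{stab} passes to the limit. Thus $(\Sigma,S')$ is admissible, and Corollary \ref{remove} gives $S\subset S'$.

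Finally, let $x\in S'\setminus S$. The normals of $\Sigma$ at $x$ lie in one of our sets $Z$, because the sheets do not cross. By the area bound, no area concentrates on $S'$. So Proposition \ref{sheet} applies to $\Sigma_j$ in a small ball around $x$ for all large $j$, and the convergence is smooth there too.
\end{proof}

\section{The min-max construction}\label{sec5}

We return to $M$. In this section $B_r(x)$ is the intersection with $M$ of a geodesic ball in a closed manifold containing $M$, and $r_0$ is a small fixed radius. Define
\[
W=\inf\{a:\ \emptyset\text{ and }M\text{ lie in the same connected component of }\KK_a\}.
\]
Covering $M$ by finitely many balls and growing them one after another shows that $W<\infty$. The relative isoperimetric inequality gives a small $v>0$ and $c>0$ such that $\EE(E)\ge c$ if $|E|=v$, and $\EE(E)\ge\EE(M)+c$ if $|M\setminus E|=v$. Hence
\begin{equation}\label{W}
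W>\max\{0,\EE(M)\}.
\end{equation}
A decreasing intersection of continua is a continuum. So $\emptyset$ and $M$ lie in the same component of $\KK_W$.

Throughout this section we assume:
\begin{equation}\label{H}
\text{the only local minimizers of $\EE$ for the distance $|E\Delta X|$ are $\emptyset$ and $M$.}
\end{equation}

\begin{lemma}\label{label}
There is a map $\ell:\{\EE<W\}\to\{0,1\}$ with $\ell(\emptyset)=0$ and $\ell(M)=1$, which is locally constant on $\KK_a$ for every $a<W$, and which satisfies $\ell(Y)\le\ell(Z)$ whenever $Y\subset Z$.
\end{lemma}

\begin{proof}
Fix $a<W$ with $a\ge\max\{0,\EE(M)\}$. A \emph{chain} is a finite sequence in $\KK_a$ whose steps have size at most $\ep$. Since $\KK_a$ is compact, we can take $\ep$ so small that no chain joins $\emptyset$ to $M$.

We claim that each $E\in\KK_a$ is joined to $\emptyset$ by a decreasing chain, or to $M$ by a chain. Put $E_0=E$, and let $E_{i+1}$ minimize $\EE$ among the subsets $X$ of $E_i$ with $|E_i\setminus X|\le\ep$. Stop at the first step of size less than $\ep$. The last set $Z_0$ has, for some $0<\eta\le\ep$, the property
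\begin{equation}\label{inner}
\EE(Y)\ge\EE(Z_0)\quad\text{for all $Y\subset Z_0$ with $|Z_0\setminus Y|\le\eta$.}
\end{equation}
If $Z_0=\emptyset$ we are done. Otherwise let $Z_{i+1}$ minimize $\EE$ among the supersets of $Z_i$ within distance $\eta$, and stop at the first step of size less than $\eta$. Property \eqref{inner} passes from $Z_i$ to $Z_{i+1}$, because for $Y\subset Z_{i+1}$ with $|Z_{i+1}\setminus Y|\le\eta$,
\[
\EE(Y)\ge\EE(Y\cup Z_i)+\EE(Y\cap Z_i)-\EE(Z_i)\ge\EE(Z_{i+1}).
\]
The last set is thus minimal among nearby subsets and among nearby supersets. By \eqref{sub} it is a nonempty local minimizer, so it equals $M$. This proves the claim. In the same way, $E$ is joined to $M$ by an increasing chain, or to $\emptyset$ by a chain.

Let $\ell(E)=0$ or $1$ according as $E$ is joined to $\emptyset$ or to $M$. This does not depend on $a$ or on small $\ep$, and it is locally constant on $\KK_a$.

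Suppose that $Y\subset Z$, with $\ell(Y)=1$ and $\ell(Z)=0$. There are an increasing chain $Y_i$ from $Y$ to $M$ and a decreasing chain $Z_i$ from $Z$ to $\emptyset$. Let $X$ minimize $\EE$ among the sets between $Y$ and $Z$. Both $Z_i\cup X$ and $Y_i\cap X$ are competitors. So \eqref{sub} gives $\EE(Z_i\cap X)\le\EE(Z_i)$ and $\EE(Y_i\cup X)\le\EE(Y_i)$. These two sequences are chains joining $X$ to $\emptyset$ and to $M$, a contradiction.
\end{proof}

A \emph{state} is a limit $(E,\mu)$ of pairs $(G_j,\mu_{G_j})$, where the sets converge in $L^1$ and the measures converge weakly on $M$. Its \emph{energy} is $\mu(M)-\int_E\kappa=\lim\EE(G_j)$. By lower semicontinuity, $\mu\ge\mu_E$.

\begin{definition}
For $U\subset M$ relatively open and $\delta>0$, let $\CC(G,U,\delta)$ be the connected component of $G$ in the compact set $\{X:\ X\Delta G\subset U,\ \EE(X)\le\EE(G)+\delta\}$. A state $(E,\mu)$ is \emph{almost minimizing in $U$} if there are $(G_j,\mu_{G_j})\to(E,\mu)$ and $\delta_j>0$ such that
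\[
\EE(G_j)-\min_{\CC(G_j,U,\delta_j)}\EE\to0 .
\]
\end{definition}

This property passes to open subsets of $U$. A \emph{test pair} is a pair of the form $U_1=B_r(p)$, $U_2=M\setminus\bar B_{4r}(p)$, with $p\in M$ and $r\le r_0$.

\begin{prop}\label{am}
There are a constant $\Lambda$ and a state $(E,\mu)$ of energy $W$ such that $\mu(B_\rho(q))\le\Lambda\rho^n$ for all $q\in M$ and $\rho\le r_0$, and such that $(E,\mu)$ is almost minimizing in at least one member of each test pair.
\end{prop}

\begin{proof}
Let $C_0\rho^n$ bound the cost, in surface and volume terms, of emptying or filling a ball of radius at most $3\rho$. Put $\Lambda=2C_0+1$, and suppose that the conclusion fails. Then every state of energy $W$ has a neighborhood in which all pairs $(G,\mu_G)$ satisfy one and the same condition of the following two types.
\begin{itemize}
\item[(I)] For a fixed ball, $\mu_G(B_\rho(q))>\Lambda\rho^n$.
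\item[(II)] For a fixed test pair and a fixed $\beta>0$, we have $\min_{\CC(G,U_i,\delta)}\EE\le\EE(G)-\beta$ for $i=1,2$ and all $\delta>0$.
\end{itemize}
The states of energy $W$ form a compact set. So there are finitely many such conditions, and a number $\eta>0$, such that every $G$ with $W-\eta\le\EE(G)\le W$ satisfies one of them. Assign one condition to each such $G$. Assign type (0) to the sets with $\EE(G)<W-\eta$. By \eqref{W} we may assume that these include $\emptyset$ and $M$.

For $j\ge1$ and $G\in\KK_W$, define a set $G'$ with $\EE(G')<W$ as follows. In type (0), $G'=G$. In type (I), $G'=G\setminus B_{3\rho}(q)$. In type (II), $G'$ is a minimizer of $\EE$ in $\CC(G,U_1,1/j)$. Join $\emptyset$ to $M$ in $\KK_W$ by a sequence with steps of size at most $1/j$. It contains consecutive sets $G_j^0,G_j^1$ with $\ell((G_j^0)')=0$ and $\ell((G_j^1)')=1$. Along a subsequence, each of the two sequences keeps a fixed condition and converges to a state, and the two states have the same underlying set $E$.

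Let $G_j$ be either sequence. Denote by $\ell_*$ the value $\ell(G_j')$ and by $\mu$ the limit measure. We express $\ell_*$ in terms of $E$.

\emph{Type (0).} Here $\EE(E)<W$ and $\ell_*=\ell(E)$.

\emph{Type (I).} Write $B_s=B_s(q)$. For $\rho\le s\le3\rho$, lower semicontinuity gives $\EE(E\setminus B_s)\le W-(\Lambda-C_0)\rho^n$. So the path $(E\setminus B_s)\cup B_t$, $0\le t\le s$, has energy at most $W-\rho^n$. It follows that $\ell(E\setminus B_{3\rho})=\ell(E\cup B_{3\rho})=\ell_*$. By monotonicity of $\ell$,
\begin{equation}\label{typeI}
\ell(X)=\ell_*\quad\text{whenever }\EE(X)<W\text{ and }X\Delta E\subset B_{3\rho}.
\end{equation}

\emph{Type (II).} Put $m=\mu-\mu_E\ge0$, so that $\EE(E)+m(M)\le W$. Along a subsequence, the continua $\CC(G_j,U_i,1/j)$ converge in the Hausdorff distance to a continuum $\Gamma_i$ containing $E$, and their minimizers converge to some $E_i\in\Gamma_i$. We have $\ell(E_1)=\ell_*$. The sets in $\Gamma_i$ agree with $E$ outside $U_i$, and the approximating measures do not change outside $\bar U_i$. So lower semicontinuity gives
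\begin{equation}\label{loc}
\EE(X)-\EE(E)\le m(\bar U_i)\ \text{ for }X\in\Gamma_i,\qquad \EE(E_i)-\EE(E)\le m(\bar U_i)-\beta .
\end{equation}
Modifications of $E$ in disjoint compact sets can be made simultaneously, and the changes of energy add. If we perform $E_1$ in $U_1$ while moving through $\Gamma_2$, or the other way around, we stay in $\KK_{W-\beta}$ by \eqref{loc}. Hence $\ell(E_2)=\ell(E_1)=\ell_*$.

We now show that both sequences have the same $\ell_*$, which is the desired contradiction.

Suppose first that $\EE(E)<W$. Then $\ell_*=\ell(E)$ in all types. For type (I) this is \eqref{typeI}. For type (II), choose $i$ with $m(\bar U_i)\le m(M)/2$. Then $\Gamma_i\subset\KK_a$ with $a=(\EE(E)+W)/2<W$, so $\ell(E_i)=\ell(E)$.

Suppose next that $\EE(E)=W$. Then $m=0$ for both sequences, and type (0) does not occur. There are three cases.

\emph{Both are of type (I).} The set $E$ with the ball $B_{3\rho}$ of $G_j^1$ removed is contained in the set $E$ with the ball $B_{3\rho}$ of $G_j^0$ added. Monotonicity of $\ell$ gives $1\le0$.

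\emph{Both are of type (II).} We can pick one member of each test pair so that their closures are disjoint. Indeed, either the two closed balls are disjoint, or the smaller lies in the closed triple of the larger. Combining the two corresponding modifications as above shows that the two values $\ell_*$ agree.

\emph{One is of each type.} Suppose that $\bar B_\rho(q)$ meets both $\bar U_1$ and $\bar U_2$. Then $2\rho\ge3r$, so $U_1\subset B_{3\rho}(q)$, and \eqref{typeI} applies to $E_1$. Otherwise $\bar B_\rho(q)$ misses some $\bar U_i$. Then the continua $\{X\setminus B_\rho:X\in\Gamma_i\}$ and $\{X\cup B_\rho:X\in\Gamma_i\}$ lie in $\KK_{W-\rho^n}$. By \eqref{typeI}, both $E_i\setminus B_\rho$ and $E_i\cup B_\rho$ have the label of the type (I) sequence. By monotonicity, so does $E_i$.
\end{proof}

\section{Regularity of the min-max limit}\label{sec6}

\begin{prop}[Selection]\label{select}
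Let $(E,\mu)$ be almost minimizing in an open set $U$ contained in a chart. Then there are data $(F_j,\kappa_j)\to(F,\kappa)$ in $C^\infty$ and sets $E_j$, with $(E_j,\mu_{E_j})\to(E,\mu)$, whose boundaries in $U$ are admissible for $(F_j,\kappa_j,K)$ and embedded outside their singular sets. The constant $K$ depends on the chart and the data, but not on $j$ or $U$.
\end{prop}

\begin{proof}
Take $G_j$ and $\delta_j$ from the definition. Put $\CC_j=\CC(G_j,U,\delta_j)$ and $\beta_j=\EE(G_j)-\min_{\CC_j}\EE$. Choose $\lambda_j>0$ with $\lambda_j\to0$ and $\beta_j/\lambda_j\to0$. Let $\psi_k\in C^\infty(M)$, $k\ge1$, be dense in $C^0(M)$, and put $c_k=2^{-k}(1+\|\psi_k\|_{C^k})^{-2}$. Define
\[
L_k(X)=\Big(\int\psi_k\,d\mu_X,\ \int_X\psi_k\Big)\in\rr^2,\qquad D(X,Y)=\sum_kc_k|L_k(X)-L_k(Y)|^2,
\]
and
\[
J_j(X)=\EE(X)+\lambda_jD(X,G_j).
\]
Below, $j$ is large and $C$ does not depend on $j$.

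\emph{Step 1: the sets $E_j$.} The functional $J_j$ is lower semicontinuous on $\CC_j$. Indeed, if a sequence loses a measure $m\ge0$ in the limit, then $\EE$ drops by $m(M)$, while the penalty changes by at most $C\lambda_jm(M)$. Let $E_j$ minimize $J_j$ on $\CC_j$. Comparison with $G_j$ gives
\begin{equation}\label{slack}
\EE(E_j)\le\EE(G_j),\qquad D(E_j,G_j)\le\beta_j/\lambda_j\to0 .
\end{equation}
Hence $(E_j,\mu_{E_j})\to(E,\mu)$. Expanding the squares around $E_j$, we find
\begin{equation}\label{expand}
0\le J_j(X)-J_j(E_j)=\EE_j(X)-\EE_j(E_j)+\lambda_jD(X,E_j)\qquad\text{for }X\in\CC_j .
\end{equation}
Here $\EE_j$ is the energy of the data $F_j=(1+f_j)F$ and $\kappa_j=\kappa-f_j'$. The functions $f_j$ and $f_j'$ have the form $2\lambda_j\sum_k c_ka_k\psi_k$ with $|a_k|\le C\|\psi_k\|_{C^0}$, so they tend to zero in $C^\infty$.

\emph{Step 2: $E_j$ satisfies the hypothesis of Theorem \ref{reg} for $F_j$.} Fix $j$ and $x\in U$, and let $B=B_\rho(x)\subset U$. Let $X$ minimize $\EE_j(X)+|X\Delta E_j|$ among the sets with $X\Delta E_j\subset B$. Put
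\[
v=|X\Delta E_j|,\qquad g=\EE_j(E_j)-\EE_j(X),
\]
so that $v\le g\le C$. It suffices to show that $g=0$ for small $\rho$, because then $X=E_j$.

As $\rho\to0$, we have $\mu_X(\bar B)\le C\mu_{E_j}(\bar B)+C\rho^{n+1}\to0$. The path $(X\cap B_s(x))\cup(E_j\setminus B_s(x))$, $0\le s\le\rho$, has energy at most $\EE(E_j)+\mu_X(\bar B)+C\rho^n$. By \eqref{slack}, $X\in\CC_j$ for small $\rho$. So \eqref{expand} gives
\begin{equation}\label{g}
g\le\lambda_jD(X,E_j).
\end{equation}

Let $\sigma=(1+f_j)(\mu_{E_j}-\mu_X)$. Then $\sigma(M)\le Cg$. Let $\varphi$ be smooth with $0\le\varphi\le1$. Compare $X$ with the set that equals $E_j$ on $\{\varphi>t\}$ and $X$ elsewhere. This set is no farther from $E_j$ than $X$ is. So for almost every $t\in(0,1)$,
\[
0\le\sigma(\{\varphi>t\})+Cv+C\HH^n\big(\{\varphi=t\}\cap(X\Delta E_j)\big).
\]
Integrating in $t$ gives $\int\varphi\,d\sigma\ge-C(1+\|\nabla\varphi\|_{C^0})v$. The same bound for $1-\varphi$ gives an upper bound. After normalization we conclude that
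\[
\Big|\int\varphi\,d\sigma\Big|\le C\|\varphi\|_{C^1}\,g\qquad\text{for every smooth }\varphi .
\]
Taking $\varphi=\psi_k/(1+f_j)$ shows that $D(X,E_j)\le Cg^2$. Then \eqref{g} gives $g\le C\lambda_jg^2$. Since $g\le C$ and $\lambda_j$ is small, $g=0$.

\emph{Step 3: the equation and stability.} Let $(\Sigma_j,S_j)$ be given by Theorem \ref{reg}. Let $Y$ be a vector field supported in $U$ and tangent to the wall, and let $X_t$ be the image of $E_j$ under $x+tY$. By \eqref{slack}, $X_t\in\CC_j$ for small $t$. Also $D(X_t,E_j)=O(t^2)$. By \eqref{expand}, $E_j$ is stationary for $\EE_j$. Hence $\Sigma_j$ is a smooth solution for the data $(F_j,\kappa_j)$.

Now let $Y$ extend $w\nu_{F_j}$, where $w\in C_c^\infty(\Sigma_j)$. For smooth $\varphi$, the first variation of $\int\varphi F_j$ along $Y$ differs from the first variation of $\int F_j$ along $\varphi Y$ by $O(\|\varphi\|_{C^1}\int|w|)$. By stationarity, the latter variation equals $\int\kappa_j\varphi\<Y,\nu\>$. Hence $|\frac{d}{dt}L_k(X_t)|\le C\|\psi_k\|_{C^1}\int|w|$ at $t=0$, and
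\[
\limsup_{t\to0}t^{-2}D(X_t,E_j)\le C\int_{\Sigma_j}w^2 .
\]
By \eqref{expand}, the second variation of $\EE_j$ is at least $-C\lambda_j\int w^2$. Proposition \ref{second} now gives \eqref{stab} with a uniform constant $K$.
\end{proof}

\begin{theorem}\label{thm-final}
For all data $(F,\kappa,\omega)$ as in Theorem \ref{thm1}, there is a nonempty almost embedded solution of \eqref{EL}, of finite area, which is properly immersed outside a closed $\HH^{n-2}$-null set.
\end{theorem}

\begin{proof}
If \eqref{H} fails, there is a local minimizer different from $\emptyset$ and $M$. Theorem \ref{reg} applies to it, and its boundary is the required solution.

Otherwise, let $(E,\mu)$ be the state of Proposition \ref{am}. By \eqref{W}, $\mu\ne0$. Let $U$ be an open set, contained in a chart, in which $(E,\mu)$ is almost minimizing. Proposition \ref{select} and the density bound for $\mu$ allow us to apply Theorem \ref{thm-cpt}. We obtain an admissible pair $(\Sigma_U,S_U)$ with $\HH^{n-2}(S_U)=0$. Since $\mu(S_U)=0$, the restriction of $\mu$ to $U$ is the measure $F\,dA$ on $\Sigma_U$, counted with multiplicity.

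We claim that $(E,\mu)$ determines $\Sigma_U$. At almost every point $x$ of the image, the sheets through $x$ have no boundary at $x$ and are all tangent. Let $\pm z$ be their normals, where $-z$ points into $M$ if $x\in\p M$. Near $x$ these sheets are limits of ordered graphs that bound $E_j$, so their normals alternate between $z$ and $-z$. The first normal is determined by the density of $E$ at $x$ on the side of $-z$. The density of $\mu$ at $x$ is the sum of the corresponding positive numbers $F(x,\pm z)$, so it determines the number of sheets. Thus $(E,\mu)$ determines which normals occur at almost every point. Taking closures in the sphere bundle proves the claim. Consequently $\Sigma_U=\Sigma_{U'}$ over $(U\cap U')\setminus(S_U\cup S_{U'})$.

There are two possibilities. Either $(E,\mu)$ is almost minimizing in some ball around every point, or there is a point $p$ at which this fails. In the second case, Proposition \ref{am} shows that $(E,\mu)$ is almost minimizing in $M\setminus\bar B_s(p)$ for all small $s$. In both cases the $\Sigma_U$ glue to an almost embedded solution $\Sigma$. It is properly immersed outside a closed set $S$, which is contained in the union of $\{p\}$ and countably many $S_U$. Since $0<\mu(M)<\infty$, it is nonempty and of finite area. If $n\ge3$, the proof is complete.

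If $n=2$, every $S_U$ is empty, and only $p$ remains. Let $B$ be a coordinate ball around $p$. Inequality \eqref{stab} holds on each $B\setminus\bar B_s(p)$ with the same $K$. So $(\Sigma,\{p\})$ is admissible in $B$, and Corollary \ref{remove} removes $p$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
If $\p\Sigma=\emptyset$, the first variation along the position vector, cut off near $S$, gives $n\int_\Sigma F=0$. This is impossible. At an interior point lying on $\p\Omega$, the form $h$ would be definite, contradicting $H_F=0$.

Finally, consider two sheets through an interior double point. Since $F$ is even, they are graphs solving the same elliptic equation. If they did not coincide near that point, the maximum principle and the Hopf lemma would give a transversal intersection. This is excluded by almost embeddedness.
\end{proof}

\appendix
\section{Proof of the variational formulas}\label{app}

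\begin{proof}[Proof of Proposition \ref{second}]
Let $e_1,\dots,e_n$ be an orthonormal tangent frame. The area vector of $x+tX$ is $\nu_t=\nu+t\nu_1+t^2\nu_2+\cdots$, where
\[
\<v,\nu_t\>=\det(v,e_1+t\p_1X,\dots,e_n+t\p_nX).
\]
The second derivative of $F(x+tX,\nu_t)$ at $t=0$ is
\[
A(\nu_1,\nu_1)+2\<\nu_F,\nu_2\>+O(|X|^2+|X||\nabla X|).
\]
The volume term contributes an error of the same size.

We have $\p_iX=w_i\nu_F+w\,\p_i\nu_F$ and $\p_i\nu_F=h_Fe_i+O(1)$. So the tangential part of $\nu_1$ is $-F\nabla w+O(|w|)$. In the determinant with $v=\nu_F$, the terms $w_i\nu_F$ drop out. Hence
\[
2\<\nu_F,\nu_2\>=w^2F\big((\tr h_F)^2-\tr(h_F^2)\big)+O(w^2(1+|h|)).
\]
Since $\tr h_F=O(1)$ by \eqref{ELc}, integration over $\Sigma$ gives the result.
\end{proof}

\begin{proof}[Proof of Proposition \ref{jacobi}]
Suppose first that $F$ and $G$ do not depend on $x$. Then $\nabla_jG=G_kh_{kj}$, where $G_k=\<D_\nu G,e_k\>$. Also $\nabla_iG_k=(D^2_\nu G\,h)_{ki}-Gh_{ki}$. The Codazzi equation and the symmetry of $D^3_\nu F$ give $\nabla_i(A_{ij}h_{kj})=\nabla_k\tr h_F$. Therefore
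\[
\div(A\nabla G)+\tr(Ah^2)G=\tr(Ah\,D^2_\nu G\,h)+G_k\nabla_k\tr h_F .
\]
Dependence on $x$ adds terms of size $O(\delta)(1+|h|)$. By \eqref{ELc}, $\nabla\tr h_F$ has this size too. Apply the formula to $G$ and to $F$, and use
\[
\div(F^2A\nabla\gamma)=F\div(A\nabla G)-G\div(A\nabla F).
\]
This gives \eqref{eqgamma}.

Along $\p\Sigma$, the vector $e^\top$ is a nonzero multiple of $n_\Sigma$. Differentiating $\<\nu_F,e\>=0$ along $v\in T\p\Sigma$ gives $\<v,hAn_\Sigma\>=O(\delta)$. So $hAn_\Sigma$ is parallel to $n_\Sigma$ up to $O(\delta)$. The vector $D_\nu\gamma$ is orthogonal to $\nu$ by homogeneity, and to $e$ by assumption. It is therefore orthogonal to $n_\Sigma$. Hence
\[
\<A\nabla\gamma,n_\Sigma\>=\<D_\nu\gamma,hAn_\Sigma\>+O(\delta)=O(\delta).\qedhere
\]
\end{proof}

\end{document}
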